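# Well-posedness and Critical Index Set of the Cauchy Problem for the Cubic Hyperbolic Schrödinger Equation on Irrational Tori

Claude

*Autonomous unpublished manuscript*

**Abstract.** This paper concerns the cubic hyperbolic Schrödinger equation
$$i\partial_tu+\partial_{x_1}^2u-\alpha^2\partial_{x_2}^2u=\pm|u|^2u,\qquad x\in\mathbb T^2,$$
where $\alpha>0$ is the ratio of the periods. Let $\mu(\alpha)$ be the irrationality exponent of $\alpha$. For irrational $\alpha$, we show that the Cauchy problem is analytically locally well-posed in $H^s$ if $s>\frac12-\frac1{\mu(\alpha)}$, and exhibits norm inflation if $0<s<\frac12-\frac1{\mu(\alpha)}$. The critical indices therefore fill the interval $[0,\frac12]$.

For almost every $\alpha$, and for every badly approximable $\alpha$, we also prove global well-posedness in $H^s$, $s>0$, for data of small mass. Results of both kinds were previously available only when $\alpha^2$ is rational. The main tool is an $L^4$ Strichartz estimate, valid for every $\alpha$, which is sharp up to constants on time intervals of logarithmic length.

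## 1. Introduction

### 1.1 The hyperbolic Schrödinger equation and well-posedness

The equation $i\partial_tu+\partial_{x_1}^2u-\partial_{x_2}^2u=\pm|u|^2u$ describes the envelope of gravity waves on deep water [17]. On a rectangular torus it can be rescaled to
$$i\partial_tu+\partial_{x_1}^2u-\alpha^2\partial_{x_2}^2u=\pm|u|^2u,\qquad u|_{t=0}=\phi,\qquad x\in\mathbb T^2=(\mathbb R/2\pi\mathbb Z)^2.\tag{1.1}$$
The sign of the nonlinearity plays no role below. We give $\mathbb T^2$ its normalized measure and write
$$Q(k)=k_1^2-\alpha^2k_2^2,\qquad S(t)\phi=\sum_{k\in\mathbb Z^2}\hat\phi(k)e^{ik\cdot x-itQ(k)}.$$
The mass $\|u\|_{L^2}^2$ is conserved. The energy is indefinite and gives no control of $H^1$.

**Definition 1.1.** Let $s>0$.

(a) Problem (1.1) is *analytically locally well-posed* (A-LWP) in $H^s$ if, for every ball of $H^s$, there is $T>0$ such that each $\phi$ in the ball has a unique solution in $C([0,T];H^s)\cap Y^s([0,T])$, depending real-analytically on $\phi$. The space $Y^s$ is defined in Section 2.

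(b) It exhibits *norm inflation* in $H^s$ if, for every $\varepsilon>0$, there is a smooth solution on an interval $[0,t]$, $t<\varepsilon$, with $\|u(0)\|_{H^s}<\varepsilon$ and $\|u(t)\|_{H^s}>1/\varepsilon$.

(c) A number $s^*\ge0$ is the *critical index* if (a) holds for $s>s^*$ and (b) holds for $0<s<s^*$.

### 1.2 Literature review

The following theorem collects what is known about (1.1).

**Theorem 1.2** ([2, 6, 10, 12, 15]).

1. If $\alpha\in\mathbb Q$, then (1.1) is A-LWP for $s>\frac12$ and exhibits norm inflation for $0<s\le\frac12$.
2. If $\alpha\notin\mathbb Q$ and $\alpha^2\in\mathbb Q$, then (1.1) is globally well-posed in $H^s$, $s>0$, for small mass.
3. For every $\alpha$, the $L^4$ Strichartz estimate at frequency $N$ holds with a loss $N^{1/4+\varepsilon}$. This gives local well-posedness for $s>\frac12$.

Part 2 is due to Liang, Shen and Wang [10]. They adapt the work of Herr and Kwak [8] on the elliptic equation, and their counting needs a symbol with integer coefficients. Parts 1 and 2 cover only countably many tori. To our knowledge, on every other torus the critical index was unknown, and there was no global result for data of small mass.

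Two further works are close to ours. Guth, Maldague and Oh [7] proved an $\ell^2$ decoupling theorem into flat rectangles and applied it to $\alpha=\sqrt2$. Together with a lattice count, their theorem should give the upper bound of Theorem 1.4 below up to a factor $N^\varepsilon$. That would suffice for the local theory but not for the global one, and we do not use decoupling. For the elliptic equation on irrational tori, Wang and Xiong [14] obtained an $L^4$ estimate with loss $(\log N)^{1/2}$.

### 1.3 Irrationality exponent

**Definition 1.3.** The *irrationality exponent* $\mu(\alpha)$ is the supremum of all $\nu$ such that $0<|\alpha-m/n|<n^{-\nu}$ for infinitely many $(m,n)\in\mathbb Z\times\mathbb N$.

On the irrational numbers, $\mu$ takes every value in $[2,\infty]$. It equals $2$ almost everywhere and at every algebraic irrational; see [3].

Oh [11] discovered that Diophantine approximation decides the regularity threshold of the periodic Majda–Biello system. Yang and Zhang [16] expressed the thresholds of general coupled KdV systems through $\mu$, and found that they fill an interval. Their idea is that when the resonance set contains a line of irrational slope, the exponent of that slope measures how closely integer frequencies can follow the line.

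We apply this idea to the null lines $k_1=\pm\alpha k_2$ of $Q$. For $N,M\ge1$, define
$$D(N,M)=\max\{j\in\mathbb N:\ |jv|\le N\text{ and }|Q(jv)|\le M\text{ for some }v\in\mathbb Z^2\setminus\{0\}\}.$$
Thus $D(N,M)$ is the length of the longest progression of frequencies, up to size $N$, that does not disperse before time $1/M$. Set
$$s_\alpha=\begin{cases}\frac12,&\alpha\in\mathbb Q,\\[2pt] \frac12-\frac1{\mu(\alpha)},&\alpha\notin\mathbb Q.\end{cases}$$

### 1.4 Main results

Let $\mathfrak C(N,M)$ be the best constant in
$$\|S(t)\phi\|_{L^4([0,1/M]\times\mathbb T^2)}\le\mathfrak C(N,M)\|\phi\|_{L^2},$$
where $\hat\phi$ is supported in an arbitrary square of side $N$.

**Theorem 1.4.** For all $\alpha>0$, $N\ge2$ and $M\ge1$,
$$\frac{D(N,M)}M\lesssim\mathfrak C(N,M)^4\lesssim1+\frac{D(N,M)+\log N}M,$$
with constants depending only on $\alpha$. If $\log N\le M\le N^2$, then $\mathfrak C(N,M)^4\sim1+D(N,M)/M$.

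The term $\log N$ cannot be dropped in general, by [10].

**Theorem 1.5.** For every $\alpha>0$, the critical index of (1.1) is $s_\alpha$.

**Corollary 1.6.** As $\alpha$ varies, the set of critical indices is exactly $[0,\frac12]$. The index is $0$ for almost every $\alpha$ and for every algebraic irrational $\alpha$.

For the global result, put
$$A(N)=\sup_{v\in\mathbb Z^2\setminus\{0\}}\frac1{|Q(v)|\,\big(1+\log_+(|v|/N)\big)^2},$$
and consider the condition
$$\liminf_{N\to\infty}\frac{A(N)}{\log N}<\infty.\tag{G}$$

**Theorem 1.7.** Condition (G) holds for almost every $\alpha$ and for every badly approximable $\alpha$. Under (G), for each $s>0$ there is $\varepsilon>0$ such that the solution of (1.1) is global whenever $\phi\in H^s$ and $\|\phi\|_{L^2}\le\varepsilon$.

| Ratio $\alpha$ | Critical index | Global for small mass | Source |
|---|---|---|---|
| rational | $\frac12$ | not addressed | [12, 15] |
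| irrational, $\alpha^2\in\mathbb Q$ | $0$ | yes | [10] |
| satisfying (G) | $0$ | yes | Theorems 1.5, 1.7 |
| any irrational | $\frac12-\frac1{\mu(\alpha)}$ | not addressed | Theorem 1.5 |

We do not settle the endpoint $s=s_\alpha$ in general, nor global existence for large mass.

Several ingredients come from earlier work.

- The passage from a lossless estimate on logarithmic time intervals to global existence is that of Herr and Kwak [8].
- The norm inflation uses the small dispersion analysis of Christ, Colliander and Tao [4].
- Applying Cauchy–Schwarz with a positive kernel to localized pieces, normalized by their masses and with no loss in the constant, is an idea of Wang and Xiong [14].
- Our Gaussian form of that step was suggested by heat-flow monotonicity [1] and stochastic localization [5].

### 1.5 Organization of the paper

Section 2 introduces the resonance function and the function spaces. Section 3 contains the Diophantine estimates. The upper bound in Theorem 1.4 is proved in Section 4, and the well-posedness statements in Section 5. Section 6 proves the lower bounds and the norm inflation. All implicit constants may depend on $\alpha$, and outside Section 4 also on the Sobolev exponents.

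## 2. Resonance function and function spaces on $\mathbb T^2$

Put $k_\pm=k_1\pm\alpha k_2$, so that $Q(k)=k_+k_-$. The resonance function is
$$B(p,q):=Q(\xi)-Q(\xi+p)-Q(\xi+q)+Q(\xi+p+q)=p_+q_-+p_-q_+.$$
Given $M\ge1$, let
$$\kappa(s)=\Big(1-\frac{|s|}M\Big)_+=\int_{\mathbb R}e^{-its}W(t)\,dt,\qquad W(t)=\frac{2\sin^2(Mt/2)}{\pi Mt^2}.$$
For finitely supported $f_i\ge0$, define
$$\mathcal E(f_1,f_2,f_3,f_4)=\sum_{\xi,p,q}\kappa(B(p,q))\,f_1(\xi)f_2(\xi+p)f_3(\xi+q)f_4(\xi+p+q).$$
We abbreviate $\mathcal E(f)=\mathcal E(f,f,f,f)$ and $\Pi_f=f(\xi)f(\xi+p)f(\xi+q)f(\xi+p+q)$.

If $u_i$ is the linear solution with Fourier coefficients $f_i$, the sum above equals $\iint Wu_1\bar u_2\bar u_3u_4\,dx\,dt$. Hölder's inequality gives
$$\mathcal E(f_1,f_2,f_3,f_4)\le\prod_{i=1}^4\mathcal E(f_i)^{1/4}.\tag{2.1}$$
Since $W\gtrsim M$ on $[0,1/M]$, the same expansion gives
$$M\,\|S(t)\phi\|^4_{L^4([0,1/M]\times\mathbb T^2)}\lesssim\mathcal E(|\hat\phi|).\tag{2.2}$$

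Next, let $V^2$ be the space of right-continuous functions of bounded quadratic variation, as in [9]. Set
$$\|u\|_{Y^s}^2=\sum_k\langle k\rangle^{2s}\big\|e^{itQ(k)}\hat u(t,k)\big\|_{V^2}^2,\qquad Y=Y^0.$$
We write $Y^s(I)$ for the restriction to a bounded interval $I=[t_0,t_1]$, and $P_F$ for the Fourier projection onto a set $F$.

The following facts are standard and do not depend on the symbol; see [9, Section 2] and [8, Section 4].

**Lemma 2.1.**

(a) $\|P_Fu\|_{Y(I)}^2$ is additive in $F$. Moreover, $\|u\|_{L^\infty(I;L^2)}\lesssim\|u\|_{Y(I)}$ and $\|S(t)\phi\|_{Y(I)}\lesssim\|\phi\|_{L^2}$.

(b) For $h\in L^1(I;L^2)$,
$$\Big\|\int_{t_0}^tS(t-t')h(t')\,dt'\Big\|_{Y(I)}\lesssim\sup_{\|v\|_{Y(I)}\le1}\Big|\int_I\int_{\mathbb T^2}h\bar v\Big|.$$

(c) If $\|S(t)P_F\phi\|_{L^4(I\times\mathbb T^2)}\le c\|\phi\|_{L^2}$ for all $\phi$, then $\|P_Fu\|_{L^4(I\times\mathbb T^2)}\lesssim c\|P_Fu\|_{Y(I)}$.

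## 3. Diophantine estimates

**Proposition 3.1.**

(a) If $s>s_\alpha$, then $D(N,1)\lesssim N^{2s}$.

(b) If $0<s<s_\alpha$, then $j\,|jv|^{-2s}$ is unbounded on the set of $(j,v)\in\mathbb N\times(\mathbb Z^2\setminus\{0\})$ with $|Q(jv)|\le1$.

(c) Condition (G) holds for every badly approximable $\alpha$ and for almost every $\alpha$. It implies $s_\alpha=0$.

*Proof.* We use throughout that $|Q(v)|\sim|v|\cdot\big||v_1|-\alpha|v_2|\big|$.

(a) If $s_\alpha=\frac12$, use $D(N,1)\le N$. Otherwise let $\nu>\mu(\alpha)$. Then $|Q(v)|\gtrsim|v|^{2-\nu}$ for all $v\ne0$. If $|jv|\le N$ and $|Q(jv)|\le1$, it follows that $j^2\lesssim(N/j)^{\nu-2}$, that is, $j\lesssim N^{1-2/\nu}$. Now take $\nu$ close to $\mu(\alpha)$.

(b) If $\alpha\in\mathbb Q$, fix $v\ne0$ with $Q(v)=0$ and let $j\to\infty$. Otherwise choose $2<\nu<\mu(\alpha)$ with $2s<1-2/\nu$. There are arbitrarily large $v$ with $|Q(v)|\le C|v|^{2-\nu}$. For these, take $j=\lfloor C^{-1/2}|v|^{\nu/2-1}\rfloor$. Then $|Q(jv)|\le1$ and $j\sim|jv|^{1-2/\nu}$.

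(c) If $\alpha$ is badly approximable, then $\inf_{v\ne0}|Q(v)|>0$, so $A$ is bounded.

Now let $\alpha$ range over a compact subinterval of $(0,\infty)$. For $v\neq0$ and $\rho\le1$, the inequality $|Q(v)|<\rho$ forces $v_2\ne0$ and $|v_1|\lesssim|v_2|$. It therefore holds on a set of measure $O(\rho|v|^{-2})$. Hence, for $L\ge1$ and $N\ge3$,
$$\big|\{\alpha:A(N)>L\log N\}\big|\lesssim\frac1{L\log N}\sum_{v\ne0}\frac1{|v|^2(1+\log_+(|v|/N))^2}\lesssim\frac1L.$$
By Fatou's lemma, the set where $\liminf A(N)/\log N>L$ has measure $O(1/L)$. So (G) holds almost everywhere.

Finally, if $A(N)$ is finite for one $N$, then $|Q(v)|\gtrsim\log^{-2}(2+|v|)$. Thus $\alpha$ is irrational and $\mu(\alpha)=2$. ∎

## 4. Proof of the Strichartz estimate

In this section we identify $k$ with $(k_+,k_-)$. Then $\mathbb Z^2$ becomes a lattice $\Gamma$ of covolume $2\alpha$, and lengths change by a bounded factor. We use the following terms.

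- A *null rectangle* is a rectangle with sides parallel to the new axes.
- A *boost* is a map $(\xi_+,\xi_-)\mapsto(\beta\xi_+,\xi_-/\beta)$. Boosts preserve $Q$, $B$, areas and null rectangles.
- The *slope* of $\xi$ is $\theta(\xi)=\xi_-/\xi_+$.

Fix $N$, $M$ and a frequency square of side $N$, and let $E\subset\Gamma$ be the set of its lattice points. Put
$$J=M+D(N,M).$$
Let $\Lambda(r)$ be the supremum of $\mathcal E(f)$ over all $f\ge0$ with $\|f\|_{\ell^2}=1$ that are supported in the intersection of $E$ with a null rectangle of area at most $r^2$. It is finite and nondecreasing in $r$. By (2.2), it suffices to prove
$$\Lambda(CN)\lesssim J+\log N.\tag{4.1}$$

### 4.1 Idea of the proof

For fixed $q$, the sum over $\xi$ and $p$ in $\mathcal E(f)$ is a nonnegative quadratic form. By Cauchy–Schwarz, we may then localize $f$ to strips parallel to $q$ at no cost. Likewise, for fixed $p$, we may localize to strips parallel to $p$. Alternating the two operations halves the frequency scale.

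The condition $B(p,q)\approx0$ says that $p$ and $q$ have nearly opposite slopes. We therefore sort the parallelograms into narrow windows of slopes and use a different localization in each window. Each halving loses $O(1)$ through degenerate parallelograms, which accounts for $\log N$. Parallelograms along a nearly null lattice vector account for $D(N,M)$.

### 4.2 Auxiliary results

We write $w=f^2$ and $w(I)=\sum_{\xi\in I}w(\xi)$. Since
$$2\Pi_f\le w(\xi)w(\xi+q)+w(\xi+p)w(\xi+p+q),$$
we have the following principle.

> **(P)** If a sum allows at most $L$ vectors $p$ for each $q$, then $\sum\Pi_f\le L\|f\|_{\ell^2}^4$.

**Lemma 4.1.** Let $\Gamma'$ be a lattice of covolume $2\alpha$ whose shortest nonzero vector has length $\lambda$.

(a) If $\Omega$ is bounded, convex and symmetric about $0$, then either $\Gamma'\cap\Omega$ lies on a line, or $\#(\Gamma'\cap\Omega)\lesssim|\Omega|$.

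(b) The disc $\{|p|\le\rho\}$ contains $O(1+\rho^2+\rho/\lambda)$ points of $\Gamma'$, of which $O(1+\rho^2)$ are primitive.

(c) A null rectangle centred at $0$, possibly degenerate, of area $O(M)$ contains $O(J)$ points of $\Gamma$ of length $O(N)$.

*Proof.* Part (a) is Pick's formula applied to the convex hull of $\Gamma'\cap\Omega$, and (b) follows from (a).

In (c), by (a) we may assume that the points are the multiples $lv$, $|l|\le j$, of one vector. Then $|jv|\lesssim N$ and $|Q(jv)|\lesssim M$. Hence $\lfloor j/C\rfloor\le D(N,M)$ for a suitable constant $C$. ∎

Let $\mathcal E'(g)$ be the part of $\mathcal E(g)$ in which
$$|p_+|\le|q_+|,\qquad|Q(q)|>M,\qquad\tfrac12\le|\theta(q)|\le2.$$
We call a function $g\ge0$ with $\|g\|_{\ell^2}=1$ *reduced at scale $r$* if the following hold.

- It lives on a boost $\Gamma'$ of $\Gamma$ whose shortest vector has length $\lambda\gtrsim\sqrt M/J$.
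- Its support has diameter $O(r)$.
- Its support lies in the boosted copy of $E$ and in a null rectangle of area at most $r^2$.

The implicit constants are fixed by the next proof.

**Lemma 4.2.** We have $\Lambda(r)\lesssim J+\Xi$, where $\Xi$ is the supremum of $\mathcal E'(g)$ over all $g$ reduced at scale $r$.

*Proof.* Let $f$ be as in the definition of $\Lambda(r)$. By symmetry we may restrict $\mathcal E(f)$ to $|p_+|\le|q_+|$. Every nonzero term then satisfies $|p|,|q|\lesssim N$ and
$$|p_-q_+|\le M+|Q(q)|.\tag{4.2}$$

**Case 1: $|Q(q)|\le M$.** For fixed $q$, (4.2) confines $p$ to a centred null rectangle of area $O(M)$, which is degenerate if $q_+=0$. By Lemma 4.1(c) and (P), the contribution is $O(J)$.

**Case 2: $|Q(q)|>M$.** Now (4.2) gives $|p_-|\le2|q_-|$. Fix $P_\pm\in2^{\mathbb Z}$ with $P_\pm\le|q_\pm|<2P_\pm$. Then $M/4<P_+P_-\le r^2$ and $P_\pm\lesssim N$. Apply the boost with $\beta=(P_-/P_+)^{1/2}$. Afterwards $\frac12\le|\theta(q)|\le2$, and the parallelogram has diameter $O(r)$.

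The square $[-\sqrt M,\sqrt M]^2$ is the image of a null rectangle with half-sides at most $2P_\pm$. By Lemma 4.1(c) it contains $O(J)$ lattice points. Counting the multiples of the shortest vector gives $\sqrt M/\lambda\lesssim J$.

Tile the original plane by null rectangles of size $\frac14P_+\times\frac14P_-$. Let $I_1,\dots,I_4$ be the tiles containing $\xi,\ \xi+p,\ \xi+q,\ \xi+p+q$. The function
$$h=\sum_iw(I_i)^{-1/2}f\mathbf 1_{I_i}$$
has norm at most $4$, and its boost is a multiple of a reduced function. So this quadruple of tiles contributes at most
$$4^4\,\Xi\prod_iw(I_i)^{1/2}\lesssim\Xi\,\big(w(I_1)w(I_3)+w(I_2)w(I_4)\big).$$

Each pair $(I_1,I_3)$ or $(I_2,I_4)$ occurs in $O(1)$ quadruples. Points of the two tiles of such a pair differ by about $P_+$ and $P_-$ in the two coordinates. A given pair of points therefore occurs for $O(1)$ values of $(P_+,P_-)$. Summing over everything gives $O(\Xi)$. ∎

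The next bound is crude, but it suffices at small scales.

**Lemma 4.3.** We have $\Lambda(r)\lesssim J+r^{2/3}$.

*Proof.* Let $g$ be reduced at scale $r$, and put $H=J+r^{2/3}$ and $w=g^2$. In $\mathcal E'(g)$ we have $|p|\lesssim|q|\sim|q_+|$. For fixed $q$, the vector $p$ lies in the parallelogram
$$\Omega_q=\{|p_+|\le|q_+|,\ |B(p,q)|\le M\},$$
which has area $4M$. By (P) and Lemma 4.1, the following terms contribute $O(H)$ in total:

- those for which $\Gamma'\cap\Omega_q$ does not lie on a line;
- among the rest, those with $p=jv$, $v$ primitive and $|j|\le H$;
- those with $|p|\le C_1\sqrt M$, where $C_1$ is a large constant.

In each remaining term, $p=jv$ with $v$ primitive and
$$|v|\lesssim r/H,\qquad|B(v,q)|\le M/H.$$
Moreover, $|p_-+\theta(q)p_+|\le M/|q_+|\lesssim C_1^{-2}|p|$. For large $C_1$ this gives $|p_+|\sim|p_-|$, so $|Q(v)|\gtrsim|v|^2$.

Fix $v$ and use
$$2\Pi_g\le w(\xi)w(\xi+p+q)+w(\xi+p)w(\xi+q).$$
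Once the diagonal $d=q\pm p$ is given, we have $B(v,q)=B(v,d)\mp2jQ(v)$. This leaves at most $1+M/(H|Q(v)|)$ values of $j$. Hence $v$ contributes $O(1+M/(H|v|^2))$.

There are $O(1)$ primitive vectors with $|v|\le1$, and each contributes $O(1+J^2/H)=O(H)$. There are $O(1+r^2/H^2)=O(H)$ other relevant vectors, and each contributes $O(1)$. Lemma 4.2 finishes the proof. ∎

### 4.3 Gaussian localization

Let $g$ be reduced at scale $r$, and let $w=g^2$. For $\frac13\le|\omega|\le3$ and $T=(t',t'')\in(0,\infty)^2$, set
$$|z|_T^2=\frac{(z_--\omega z_+)^2}{t'}+\frac{(z_-+\omega z_+)^2}{t''},\qquad\gamma_T(z)=c_Te^{-|z|_T^2},\qquad m_T(z)=\sum_yw(y)\gamma_T(z-y),$$
where $c_T$ is chosen so that $\int\gamma_T=1$. Then $\int m_T=1$.

For a parallelogram with vertices $\xi_1,\dots,\xi_4$ and centre $\zeta=\xi+\frac{p+q}2$, define
$$\mathcal G_T^\omega=\int_{\mathbb R^2}\frac{\prod_{i=1}^4\gamma_T(z-\xi_i)^{1/2}}{m_T(z)}\,dz.$$
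We have
$$\sum_i|z-\xi_i|_T^2=4|z-\zeta|_T^2+|p|_T^2+|q|_T^2,$$
and therefore
$$\mathcal G_T^\omega=e^{-(|p|_T^2+|q|_T^2)/2}\,G_T^\omega,\qquad G_T^\omega=\int\frac{\gamma_T(z-\zeta)^2}{m_T(z)}\,dz\ge1.\tag{4.3}$$
The last inequality is Cauchy–Schwarz.

**Lemma 4.4.** The quantity $G_T^\omega$ is nonincreasing in $t'$ and in $t''$. For each fixed $q$, so is
$$e^{|q|_T^2/2}\sum_{\xi,p}\kappa(B(p,q))\,\Pi_g\,\mathcal G_T^\omega.$$
The same holds with $p$ and $q$ interchanged.

*Proof.* If $\widetilde T\ge T$ in both components, then $\gamma_{\widetilde T}=\gamma_T*\pi$ for a probability measure $\pi$. By Cauchy–Schwarz,
$$|F*\pi|^2\le(m_T*\pi)\cdot\big((|F|^2/m_T)*\pi\big).$$
Hence $\int|\sigma*\gamma_T|^2/m_T$ is nonincreasing in $T$ for every finitely supported complex measure $\sigma$. Taking $\sigma=\delta_\zeta$ proves the first claim.

For the second, note that
$$\gamma_T(z-\xi)^{1/2}\gamma_T(z-\xi-q)^{1/2}=e^{-|q|_T^2/4}\,\gamma_T(z-\xi-q/2).$$
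So the quantity in question equals
$$\int W(t)\int\frac{|\sigma_t*\gamma_T|^2}{m_T}\,dz\,dt,\qquad\sigma_t=\sum_\xi g(\xi)g(\xi+q)e^{itB(\xi,q)}\delta_{\xi+q/2}.$$
Since $W\ge0$, the claim follows. ∎

Let $\mathcal G_t^*$ be the supremum of $\mathcal G_T^\omega$ over $\frac13\le|\omega|\le3$ and $T\in[t,2t]^2$. The point of the next lemma is that it is uniform in $\omega$.

**Lemma 4.5.** There is an absolute constant $c_0>0$ such that, for all $t>0$:

(a) $\displaystyle\sum_{\xi,p,q}\kappa(B(p,q))\,\Pi_g\,\mathcal G_t^*\,e^{c_0(|p|^2+|q|^2)/t}\lesssim\Lambda(\min\{r,\sqrt t\})$.

(b) $\displaystyle\sum_{p\in F}\sum_{\xi,q}\Pi_g\,\mathcal G_t^*\lesssim\#F$ for every finite set $F$. The same holds with $p$ and $q$ interchanged.

*Proof.* Tile the plane by squares of side $\sqrt t$ with sides parallel to the axes. Let $I(\xi)$ be the tile containing $\xi$. For $T\in[t,2t]^2$ we have $c_T\sim1/t$ and $|z|_T^2\sim|z|^2/t$.

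If $y\in I(\xi_i)$, then $|z-y|_T^2\le\frac32|z-\xi_i|_T^2+C$. Hence
$$m_T(z)\gtrsim t^{-1}w(I(\xi_i))\,e^{-\frac32|z-\xi_i|_T^2},\qquad i=1,\dots,4.$$
Taking the geometric mean of these four bounds gives
$$\mathcal G_T^\omega\lesssim\prod_iw(I(\xi_i))^{-1/4}\cdot\frac1t\int e^{-\frac18\sum_i|z-\xi_i|_T^2}\,dz.$$
Put $\tilde g(\xi)=g(\xi)w(I(\xi))^{-1/4}$ on the support of $g$, and $\tilde g=0$ elsewhere. We obtain, for some $c_0>0$,
$$\Pi_g\,\mathcal G_t^*\lesssim\Pi_{\tilde g}\,e^{-2c_0(|p|^2+|q|^2)/t},\qquad\|\tilde g\mathbf 1_I\|_{\ell^2}=w(I)^{1/4}.\tag{4.4}$$

(a) By (2.1), four tiles $I_1,\dots,I_4$ contribute at most
$$C\,\Lambda(\min\{r,\sqrt t\})\;e^{-c\max_{i,j}\operatorname{dist}(I_i,I_j)^2/t}\prod_iw(I_i)^{1/4}.$$
Bound the product by $\sum_iw(I_i)$ and sum over the tiles.

(b) Fix $p$ and apply to $\Pi_{\tilde g}$ the inequality preceding (P). The sum over $\xi$ and $q$ is at most
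$$C\sum_{I,I'}\big(w(I)w(I')\big)^{1/2}e^{-c\operatorname{dist}(I,I')^2/t}\lesssim1.\qquad∎$$

### 4.4 Proof of the upper bound in Theorem 1.4

**Proposition 4.6.** Let $r\ge2$, $n=\lceil2\log_2r\rceil$ and $r_0=Mn^3\eta^{-2}$, where $\eta>0$ is sufficiently small. Every $g$ reduced at scale $r$ satisfies
$$\mathcal E'(g)\lesssim J+n+\Lambda(r_0)+\eta\Lambda(r),$$
with a constant independent of $\eta$.

*Proof.* Put $\delta=\eta/n$, and let $\omega$ range over the points of $\delta\mathbb Z$ with $\frac13\le|\omega|\le3$. Define
$$\chi_\omega(\xi)=\big(1-|\theta(\xi)-\omega|/\delta\big)_+,$$
with $\chi_\omega(\xi)=0$ if $\xi_+=0$. For each $\xi$, at most two of these numbers are nonzero. Their sum is at most $1$, and it equals $1$ when $\frac12\le|\theta(\xi)|\le2$.

Define
$$\Psi(T)=\sum_\omega\sum_{\xi,p,q}\chi_\omega(q)\,\kappa(B(p,q))\,\Pi_g\,\mathcal G_T^\omega.$$
Let $\widetilde\Psi(T)$ be the same sum with $\chi_{-\omega}(p)$ in place of $\chi_\omega(q)$. For $0\le i\le n$, set
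$$t_i=2^ir_0^2,\qquad T_i=(t_i,t_i),\qquad T_i'=(t_i,t_{i+1}).$$
Since $t_n\ge r^2$, (4.3) and Lemma 4.5(a) give
$$\mathcal E'(g)\lesssim\Psi(T_n),\qquad\Psi(T_0)\lesssim\Lambda(r_0).\tag{4.5}$$

**Step 1: one halving in each direction.** If $\chi_\omega(q)\ne0$, then $|q_--\omega q_+|\le\delta|q|$. Hence
$$|q|^2_{T_i'}-|q|_{T_{i+1}}^2\le\delta^2|q|^2/t_i.$$
Apply Lemma 4.4 for each $\omega$ and $q$. For small $\eta$ we have $e^{\delta^2u}-1\lesssim\delta^2e^{c_0u}$ for all $u\ge0$. So Lemma 4.5(a) gives
$$\Psi(T_{i+1})-\Psi(T_i')\le\sum_\omega\sum_{\xi,p,q}\chi_\omega(q)\big(e^{\delta^2|q|^2/t_i}-1\big)\kappa(B)\,\Pi_g\,\mathcal G^\omega_{T_i'}\le C\delta^2\Lambda(r).$$
If $\chi_{-\omega}(p)\ne0$, then $|p_-+\omega p_+|\le\delta|p|$. The same argument with $p$ fixed gives
$$\widetilde\Psi(T_i')-\widetilde\Psi(T_i)\le C\delta^2\Lambda(r).$$
Summing over $0\le i<n$, we obtain
$$\Psi(T_n)\le\Psi(T_0)+Cn\delta^2\Lambda(r)+\mathcal R,\tag{4.6}$$
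where
$$\mathcal R=\sum_{i=0}^{n-1}\sum_\omega\sum_{\xi,p,q}\big|\chi_\omega(q)-\chi_{-\omega}(p)\big|\,\kappa(B)\,\Pi_g\,\big|\mathcal G_{T_i'}^\omega-\mathcal G_{T_i}^\omega\big|.$$

**Step 2: the remainder.** We divide the terms of $\mathcal R$ into three cases.

*Case 1: $\min\{|p|,|q|\}\le1/n$.* By Lemma 4.1(b), there are $O(1+(n\lambda)^{-1})$ lattice vectors of length at most $1/n$. By Lemma 4.5(b), these terms contribute $O(n+\lambda^{-1})=O(n+J)$.

*Case 2: $|p||q|\ge M\delta^{-2}$.* Suppose that $\chi_\omega(q)\ne0$ for some $\omega$. Then $|\theta(q)|\le4$, and $|B(p,q)|\le M$ implies
$$|p_-+\theta(q)p_+|\le M/|q_+|\lesssim\delta^2|p|.$$
For small $\eta$ it follows that $|p_+|\gtrsim|p|$, and then $|\theta(p)+\theta(q)|\lesssim\delta^2$. The same conclusion holds if $\chi_{-\omega}(p)\ne0$ for some $\omega$. Therefore
$$\sum_\omega|\chi_\omega(q)-\chi_{-\omega}(p)|\lesssim\delta.$$
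By Lemma 4.5(a), these terms contribute $O(n\delta\Lambda(r))=O(\eta\Lambda(r))$.

*Case 3: the remaining terms.* Here $|p|,|q|\le nM\delta^{-2}=r_0$. Follow the path $T_0,T_0',T_1,T_1',\dots,T_n$. Along it, the exponential factor in (4.3) increases and stays in $[c,1]$, while $G_T^\omega$ decreases by Lemma 4.4. Hence
$$\sum_i\big|\mathcal G_{T_i'}^\omega-\mathcal G_{T_i}^\omega\big|\le2G_{T_0}^\omega\lesssim\mathcal G_{T_0}^\omega.$$
By Lemma 4.5(a), these terms contribute $O(\Lambda(r_0))$.

Combining the three cases with (4.5) and (4.6) proves the proposition. ∎

*Proof of (4.1).* Insert Proposition 4.6 into Lemma 4.2, and fix $\eta$ small enough to absorb the term $\eta\Lambda(r)$. This gives
$$\Lambda(r)\lesssim J+\log r+\Lambda(CM\log^3r),\qquad r\ge2.$$
Apply this twice, first with $r=CN$ and then with $r_1=CM\log^3r$. Then use Lemma 4.3 at the scale $CM\log^3r_1$. The result is
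$$\Lambda(CN)\lesssim J+\log N+\log r_1+M^{2/3}\log^2r_1.$$
By Young's inequality, $M^{2/3}\log^2r_1\le M+\log^6r_1$. Since $\log^6r_1\lesssim M+\log N$, (4.1) follows. ∎

## 5. Proofs of the well-posedness results

Fix a dyadic number $N\ge2$. Write $u_N=P_{\{|k|\le N\}}u$, and $u_K=P_{\{K/2<|k|\le K\}}u$ for dyadic $K>N$. Define
$$\|\phi\|_{H_N^s}^2=\sum_{K\ge N}(K/N)^{2s}\|\phi_K\|_{L^2}^2,\qquad\|u\|_{Y_N^s}^2=\sum_{K\ge N}(K/N)^{2s}\|u_K\|_{Y(I)}^2.$$
Uniformly in $N$,
$$N^{-s}\|\phi\|_{H^s}\lesssim\|\phi\|_{H_N^s}\lesssim\|\phi\|_{L^2}+N^{-s}\|\phi\|_{H^s}.\tag{5.1}$$

**Lemma 5.1.** Let $0<2\sigma<s$ and $I=[t_0,t_0+1/M]$. Assume that
$$\mathfrak C(K,M)\le b\,(K/N)^\sigma\quad\text{for all dyadic }K\ge N.$$
There is $\varepsilon_0=\varepsilon_0(\alpha,s,\sigma)>0$ with the following property. If $b^2\|\phi\|_{H_N^s}\le\varepsilon_0$, then (1.1) has a solution $u\in C(I;H^s)\cap Y^s(I)$ with $u(t_0)=\phi$ and
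$$\sup_{t\in I}\|u(t)\|_{H_N^s}\lesssim\|\phi\|_{H_N^s}.$$
This solution depends analytically on $\phi$ and conserves mass.

*Proof.* Let $K'\le K$, and divide the frequencies of $u_K$ into squares $F$ of side $K'$. The products $(P_Fu_K)v_{K'}$ are almost orthogonal in $L^2$. So Lemma 2.1(a),(c) gives
$$\|u_Kv_{K'}\|_{L^2(I\times\mathbb T^2)}\lesssim b^2(K'/N)^{2\sigma}\|u_K\|_Y\|v_{K'}\|_Y.$$

Consider a product of three functions $u^1,u^2,u^3$ at frequencies $K_1\ge K_2\ge K_3$, one of them conjugated. Test it against $v_{K_0}$. The integral vanishes unless $K_0\lesssim K_1$. Pairing $u^1$ with $u^3$ and $u^2$ with $v$, we bound it by
$$Cb^4(K_2/N)^{2\sigma}(K_3/N)^{2\sigma}\|v_{K_0}\|_Y\prod_{i=1}^3\|u^i_{K_i}\|_Y.$$
The sums over $K_2$ and $K_3$ converge because $2\sigma<s$. The sum over $K_1\gtrsim K_0$ is handled by Schur's test with the factor $(K_0/K_1)^s$. By Lemma 2.1(b),
$$\Big\|\int_{t_0}^tS(t-t')\big(u^1\overline{u^2}u^3\big)\,dt'\Big\|_{Y_N^s}\lesssim b^4\prod_{i=1}^3\|u^i\|_{Y_N^s}.\tag{5.2}$$
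The contraction principle in $C(I;H^s)\cap Y^s(I)$ now gives the solution, the bound and the analytic dependence.

Finally, $\sum_K\|u_K\|_{L^4(I\times\mathbb T^2)}<\infty$. We may therefore let $K\to\infty$ in the identity for the time derivative of $\|P_{\{|k|\le K\}}u\|_{L^2}^2$, which shows that mass is conserved. ∎

**Proof of the positive part of Theorem 1.5.** Let $s>s_\alpha$, and choose $s_\alpha<2\sigma'<2\sigma<s$. Theorem 1.4 and Proposition 3.1(a) give
$$\mathfrak C(K,M)\le\mathfrak C(K,1)\lesssim K^{\sigma'}.$$
Bernstein's inequality gives $\mathfrak C(K,M)\lesssim M^{-1/4}K^{1/2}$. Interpolating, $\mathfrak C(K,M)\lesssim M^{-a}K^\sigma$ for some $a>0$.

So Lemma 5.1, with $N=2$ and $M$ large, applies on any given ball of $H^s$. Uniqueness in $C([0,T];H^s)\cap Y^s$ follows by applying (5.2) to the difference of two solutions on short intervals, where $b$ is small. ∎

**Proof of Theorem 1.7.** The first assertion is Proposition 3.1(c). Assume (G), and put
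$$M(N)=A(N)+\log N.$$
This function is finite, nondecreasing and at least $1$.

Let $K\ge N$. If $|jv|\le K$ and $|Q(jv)|\le M(N)$, then
$$j^2\le M(N)A(N)\big(1+\log(K/N)\big)^2.$$
Hence $D(K,M(N))\le M(N)(1+\log(K/N))$, and Theorem 1.4 gives
$$\mathfrak C(K,M(N))^4\lesssim1+\log(K/N).$$
So the hypothesis of Lemma 5.1 holds with $M=M(N)$, $\sigma=s/4$ and a constant $b$ independent of $N$.

By (5.1), there are $\varepsilon>0$ and $l\in\mathbb N$, independent of $N$, with the following property. If
$$\|u(t_0)\|_{L^2}\le\varepsilon,\qquad\|u(t_0)\|_{H^s}\le\varepsilon N^s,$$
then the solution extends to $t_1=t_0+1/M(N)$, and
$$\|u(t_1)\|_{L^2}\le\varepsilon,\qquad\|u(t_1)\|_{H^s}\le\varepsilon(2^lN)^s.$$
Choose a dyadic $N_0$ with $\|\phi\|_{H^s}\le\varepsilon N_0^s$ and iterate. The solution exists up to the time
$$\sum_{i\ge0}\frac1{M(2^{li}N_0)}.$$

By (G), there are $L$ and arbitrarily large $N$ with $M(N)\le L\log N$. For such $N$, the terms with $\sqrt N\le2^{li}N_0\le N$ add up to at least $c/(lL)$. The series therefore diverges. Negative times follow from the symmetry $u(t)\mapsto\bar u(-t)$. ∎

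## 6. Sharpness of the estimates

### 6.1 The lower bounds in Theorem 1.4

Let $j=D(N,M)$, let $v$ be a corresponding vector, and take $\phi=\sum_{l=0}^je^{ilv\cdot x}$. Then $|S(t)\phi|\gtrsim j$ whenever
$$0\le t\le\frac1{10M},\qquad\operatorname{dist}(v\cdot x,2\pi\mathbb Z)\le\frac1{10j}.$$
This set has measure comparable to $(Mj)^{-1}$. Since $\|\phi\|_{L^2}^4\sim j^2$, we get $\mathfrak C(N,M)^4\gtrsim j/M$.

If $M\le N^2$, take $\hat\phi=\mathbf 1_{[0,N]^2}$ instead. Then $|S(t)\phi|\gtrsim N^2$ for $|x|\le c/N$ and $0\le t\le c/N^2$. This gives $\mathfrak C(N,M)\gtrsim1$ and completes the proof of Theorem 1.4. ∎

### 6.2 Norm inflation

Let $0<s<s_\alpha$. Fix a nonzero real function $\psi\in C_c^\infty(-1,1)$. For $j\in\mathbb N$, consider on $\mathbb T_j=\mathbb R/2\pi j\mathbb Z$, with Lebesgue measure, the problem
$$i\partial_tV+\nu\partial_y^2V=\pm|V|^2V,\qquad V(0)=\psi.$$
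For $\nu=0$ its solution is $V^0=\psi e^{\mp it\psi^2}$.

The space $H^1(\mathbb T_j)$ is an algebra, uniformly in $j$, and the linear flow is unitary on it. As long as $\|V-V^0\|_{H^1}\le1$ and $t\le T$, we therefore have
$$\|(V-V^0)(t)\|_{H^1}\le C_T|\nu|+C_T\int_0^t\|V-V^0\|_{H^1}\,dt'.$$
By Gronwall's inequality, there is $\nu_T>0$, independent of $j$, such that for $|\nu|\le\nu_T$ the smooth solution $V$ exists on $[0,T]$ and satisfies $\|V-V^0\|_{H^1}\le1$ there.

For large $T$ we have $\|V^0(T)\|_{\dot H^1}\gtrsim T$ and $\|V^0(T)\|_{\dot H^2}\lesssim T^2$. The interpolation inequality
$$\|\cdot\|_{\dot H^1}^{2-s}\le\|\cdot\|_{\dot H^s}\|\cdot\|_{\dot H^2}^{1-s}$$
gives $\|V^0(T)\|_{\dot H^s}\gtrsim T^s$. Hence $\|V(T)\|_{\dot H^s}\gtrsim T^s$, uniformly in $j$ and $|\nu|\le\nu_T$.

Now let $|Q(jv)|\le1$ with $v\ne0$, let $\rho>0$, and set
$$a=\rho\,j^{1/2}|jv|^{-s},\qquad\nu=a^{-2}Q(jv),\qquad u(t,x)=a\,V(a^2t,\,jv\cdot x).$$
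Then $u$ is a smooth solution of (1.1) as long as $V$ exists. Comparing Fourier coefficients gives
$$\|u(t)\|_{\dot H^s(\mathbb T^2)}=\frac\rho{\sqrt{2\pi}}\|V(a^2t)\|_{\dot H^s(\mathbb T_j)},\qquad\|u(0)\|_{L^2}\le\rho\|\psi\|_{L^2}.$$

Given $\varepsilon>0$, we choose the parameters in the following order.

1. Take $\rho$ so small that $\|u(0)\|_{H^s}<\varepsilon$ for all $j$ and $v$.
2. Take $T$ so large that the lower bound $c\rho T^s$ exceeds $1/\varepsilon$.
3. By Proposition 3.1(b), take $(j,v)$ for which $a$ is so large that $a^{-2}\le\nu_T$ and $Ta^{-2}<\varepsilon$.

Then $\|u(Ta^{-2})\|_{H^s}>1/\varepsilon$. This completes the proof of Theorem 1.5. Corollary 1.6 follows from the properties of $\mu$ recalled in Section 1.3. ∎

## References

1. J. Bennett, N. Bez, A. Carbery and D. Hundertmark, Heat-flow monotonicity of Strichartz norms, *Anal. PDE* 2 (2009).
2. J. Bourgain and C. Demeter, Decouplings for curves and hypersurfaces with nonzero Gaussian curvature, *J. Anal. Math.* 133 (2017).
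3. Y. Bugeaud, *Approximation by Algebraic Numbers*, Cambridge University Press, 2004.
4. M. Christ, J. Colliander and T. Tao, Ill-posedness for nonlinear Schrödinger and wave equations, arXiv:math/0311048.
5. R. Eldan, Thin shell implies spectral gap up to polylog via a stochastic localization scheme, *Geom. Funct. Anal.* 23 (2013).
6. N. Godet and N. Tzvetkov, Strichartz estimates for the periodic non-elliptic Schrödinger equation, *C. R. Math. Acad. Sci. Paris* 350 (2012).
7. L. Guth, D. Maldague and C. Oh, $\ell^2$ decoupling theorem for surfaces in $\mathbb R^3$, arXiv:2403.18431.
8. S. Herr and B. Kwak, Strichartz estimates and global well-posedness of the cubic NLS on $\mathbb T^2$, *Forum Math. Pi* 12 (2024).
9. S. Herr, D. Tataru and N. Tzvetkov, Global well-posedness of the energy-critical nonlinear Schrödinger equation with small initial data in $H^1(\mathbb T^3)$, *Duke Math. J.* 159 (2011).
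10. R. Liang, S. Shen and Y. Wang, Sharp Strichartz estimates on quadratic irrational tori, arXiv:2609.21069.
11. T. Oh, Diophantine conditions in well-posedness theory of coupled KdV-type systems: local theory, *Int. Math. Res. Not.* (2009).
12. S. Shen and Y. Wang, Norm inflation for the cubic hyperbolic NLS on $\mathbb T^2$, arXiv:2606.19309.
13. E. M. Stein, *Harmonic Analysis*, Princeton University Press, 1993 (general reference for almost orthogonality and Schur's test).
14. M. Wang and Y. Xiong, Strichartz estimates on two-dimensional irrational tori, arXiv:2610.09689.
15. Y. Wang, Periodic cubic hyperbolic Schrödinger equation on $\mathbb T^2$, *J. Funct. Anal.* 265 (2013).
16. X. Yang and B.-Y. Zhang, Well-posedness and critical index set of the Cauchy problem for the coupled KdV-KdV systems on $\mathbb T$, arXiv preprint, July 2019.
17. V. E. Zakharov, Stability of periodic waves of finite amplitude on the surface of a deep fluid, *J. Appl. Mech. Tech. Phys.* 9 (1968).
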